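\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\BA}{\mathbb{A}}
\newcommand{\BE}{\mathbb{E}}
\newcommand{\BF}{\mathbb{F}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BR}{\mathbb{R}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\bs}{\backslash}
\newcommand{\eps}{\varepsilon}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[The Weyl bound for three varying cubic levels]{The Weyl bound for triple product $L$-functions with three varying cubic levels}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove the Weyl bound for the central value of the triple product $L$-function of three newforms whose levels are pairwise coprime cubes of squarefree integers. All three forms vary, their levels may have any relative sizes, and the bound is unconditional. We also prove the Weyl bound for Rankin--Selberg $L$-functions of two varying newforms of coprime cubic levels, with tame nebentypus. The proof uses Ichino's formula, a fourth moment inequality for $\GL_2(\BF_p)$, a weighted H\"older inequality and the spectral gap for Hecke operators.
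\end{abstract}

\keywords{triple product $L$-function, Rankin--Selberg $L$-function, Weyl bound, cubic level, simple supercuspidal representation}
\subjclass[2020]{11F66, 11F67, 11F70.}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background and main theorem}

An automorphic $L$-function of conductor $C$ satisfies the convexity bound $C^{1/4+\eps}$ at the central point. The subconvexity problem asks for a smaller exponent, and the estimate $C^{1/6+\eps}$ is called the Weyl bound. For $\GL_1$ and $\GL_2$, subconvexity is known in all aspects \cite{MV10}. The Weyl bound is known in far fewer cases, among them Dirichlet $L$-functions \cite{CI00,PY23}.

For the triple product $L(1/2,f_1\times f_2\times f_3)$ with $f_1$ and $f_2$ fixed, subconvexity is due to Bernstein and Reznikov \cite{BR10} in the spectral aspect, and to Venkatesh \cite{Ven10} and Hu \cite{Hu17} in the level aspect. Blomer, Jana and Nelson \cite{BJN23} reached the Weyl bound in the spectral aspect. Miao and Zhang \cite{MZ25} found a level aspect counterpart. They take holomorphic forms of levels $1,1,p^3$ and weights $k,k,2k$, with $k$ large in terms of $\eps$, and obtain the bound $p^{2+2\theta+\eps}$. Here $\theta\le 7/64$ is an admissible exponent towards the Ramanujan conjecture, and the Weyl bound corresponds to $\theta=0$. Yang \cite{Yan26} then proved the Weyl bound for the standard $L$-function in level $p^3$, over number fields and with central character. He explains there why his method does not give the Rankin--Selberg case for a general central character.

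Less is known when several levels vary. Holowinsky and Munshi \cite{HM13} obtained subconvexity for Rankin--Selberg $L$-functions of two coprime levels in restricted ranges. Hu, Michel and Nelson \cite{HMN22} proved it, with an unspecified exponent, for a large class of pairs and triples. Humphries and Yang \cite{HY26} give explicit exponents when one conductor is much smaller than the other. Peng \cite{Pen25} reached the Weyl bound for certain jointly ramified pairs whose conductors lie in a suitable range.

We prove the Weyl bound with three independently varying levels. By a newform we mean a cuspidal holomorphic or Maass newform. We say that it has \emph{size at most $R$} if its weight (in the holomorphic case) or its Laplace eigenvalue (in the Maass case) is at most $R$.

\begin{thm}\label{main}
Let $q_1,q_2,q_3$ be pairwise coprime squarefree positive integers. Let $f_i$ be a newform of level $q_i^3$, trivial nebentypus and size at most $R$. Then
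\[
L\left(\tfrac12,f_1\times f_2\times f_3\right)\ll_{R,\eps}(q_1q_2q_3)^{2+\eps}.
\]
\end{thm}

The conductor is $(q_1q_2q_3)^{12}$, so this is the Weyl bound in all three levels at once. The case $q_1=q_2=1$, $q_3=p$ removes both the loss $p^{2\theta}$ and the conditions on the weights from \cite{MZ25}.

The proof allows the forms to share tame ramification. Let $q$ be squarefree and $d\mid q$. A newform has \emph{type $(d,q)$} if its level is $d^3m$ with $m\mid(q/d)^2$ and the conductor of its nebentypus divides $q$.

\begin{thm}\label{general}
Let $q=q_1q_2q_3$ be squarefree. Let $f_i$ be a newform of type $(q_i,q)$ and size at most $R$, and suppose that the product of the three nebentypus characters is trivial. Let $r$ be the product of the primes that divide $q$ but not the level of $f_1$. Then
\[
L\left(\tfrac12,f_1\times f_2\times f_3\right)\ll_{R,\eps}q^{2+\eps}\left(1+\frac{q_1}{r^{1-2\theta}}\right)^{1/2}.
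\]
\end{thm}

The conductor is again $q^{12}$. In particular the Weyl bound holds whenever $q_1=1$. To deduce Theorem \ref{main}, number the forms so that $q_1$ is the smallest of the $q_i$. Then $r=q_2q_3\ge q_1^2$, and $r^{1-2\theta}\ge q_1$ because $\theta\le1/4$.

\begin{thm}\label{rs}
Let $q=q_2q_3$ be squarefree. For $i=2,3$, let $f_i$ be a newform of type $(q_i,q)$ and size at most $R$. Then for real $t$ with $|t|\le R$,
\[
L\left(\tfrac12+it,f_2\times f_3\right)\ll_{R,\eps}q^{1+\eps}.
\]
\end{thm}

\begin{rmk}
The conductor in Theorem \ref{rs} is $q^6$, and no relation between the two nebentypus characters is assumed. For coprime cubic levels $M$ and $N$ the bound reads $(MN)^{1/3+\eps}$. Taking $f_2$ of level one gives the Rankin--Selberg bound left open in \cite{Yan26}, over $\BQ$ and for an unramified fixed form.
\end{rmk}

\begin{rmk}
We do not go below the exponent $1/6$. That would require cancellation in an integral which we estimate by absolute values. Our argument also does not cover a prime at which two of the forms have conductor $p^3$, or levels divisible by $p^4$.
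\end{rmk}

\subsection{Outline of methods}

Like \cite{BR10,Ven10,MV10}, we estimate a period $\int\phi_1\phi_2\phi_3$ of $L^2$-normalized automorphic forms. At each prime $p\mid q$ we take all three vectors to be eigenvectors of the pro-$p$ Iwahori subgroup, with characters whose product is trivial. These are localized vectors in the sense of \cite{HNS19,NV21}. Ichino's formula then shows that the central value is at most $q^{2+\eps}|\int\phi_1\phi_2\phi_3|^2$. The Weyl bound therefore follows from
\[
\int|\phi_1\phi_2\phi_3|\ll q^{\eps}.
\]

Sharp $L^4$ bounds for two of the forms would give this, but we do not have such bounds for supercuspidal vectors. Instead we choose the H\"older exponents prime by prime. At $p\mid q$ we measure the form of conductor $p^3$ in $L^2$ and the other two in $L^4$. This is possible because, for those two vectors, the $L^4$ norm over a maximal compact subgroup at $p$ is bounded by the $L^2$ norm (Lemma \ref{finite}). That inequality is purely local, so it can be applied at some primes while the variables at the others are held fixed. It is an analogue of the fact that a complete set of mutually unbiased bases is a $2$-design \cite{KR05}.

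Proposition \ref{holder} combines the local inequalities, in the spirit of the Loomis--Whitney inequality \cite{LW49}. It leaves one term, the $L^2$ norm of a partial average of $|\phi_1|^2$. This average is dominated by a Hecke operator at $r$ applied to a function of level $q_1$, and the spectral gap finishes the proof. No trace formula is used.

\medskip
\noindent\textbf{Notation.}
Throughout, $q$ is squarefree, $\nu(q)$ is its number of prime factors, and $S=\{p\mid q\}\cup\{\infty\}$. A superscript $S$ removes the Euler factors in $S$. Implied constants may depend on $R\ge1$ and on $\eps>0$, whose value may change from line to line. We write $A=q^{o(1)}$ for $q^{-\eps}\ll A\ll q^{\eps}$, and use $C^{\nu(q)}=q^{o(1)}$ for constants $C>0$ without comment. Finally, $e(x)=e^{2\pi ix}$.

\section{Preliminaries and Background}

\subsection{Automorphic forms and $L$-functions}

Let $G=\GL_2$, with center $Z$, upper triangular subgroup $B$ and upper unipotent subgroup $N$. Put
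\[
a(y)=\begin{pmatrix}y&0\\0&1\end{pmatrix},\quad n(x)=\begin{pmatrix}1&x\\0&1\end{pmatrix},\quad K_p=G(\BZ_p),\quad K_f=\prod_pK_p.
\]
We give $X=Z(\BA)G(\BQ)\bs G(\BA)$ and all compact groups their invariant probability measures. Haar measures on $\BQ_p^\times$ and $\PGL_2(\BQ_p)$ give volume one to $\BZ_p^\times$ and $\PGL_2(\BZ_p)$. For a compact subgroup $U$ of $G(\BA_f)$ and a function $F$ on $X$, write
\[
\BE_UF(g)=\int_UF(gu)\,du .
\]

Let $\pi$ be the unitary cuspidal representation generated by a newform of size at most $R$ and level dividing $q^3$, with Hecke eigenvalues $\lambda(n)$. By \cite{HL94} and \cite{Li10},
\begin{equation}\label{adjoint}
L^S(1,\pi,\Ad)=q^{o(1)},\qquad \sum_{(n,q)=1}\frac{|\lambda(n)|^2}{n^{1+\eps}}\ll q^{\eps}.
\end{equation}
At unramified primes we have $|\lambda(p)|\le p^\theta+p^{-\theta}$ with $\theta\le7/64$, and the exponent of $\pi_\infty$ is also at most $7/64$ \cite{KS03}.

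Let $\psi$ be the standard character of $\BQ\bs\BA$. The $\psi_v$-Whittaker model of $\pi_v$ carries the invariant norm $\|W_v\|^2=\int|W_v(a(y))|^2\,d^\times y$. We call $W=\prod_vW_v$ \emph{normalized} if $\|W_v\|=1$ for $v\in S$, and $W_p$ is spherical with $W_p(1)=1$ for $p\notin S$. Put
\[
\Sigma_W(g)=\sum_{\xi\in\BQ^\times}W(a(\xi)g).
\]
Let $\phi\in\pi$ be a pure tensor, spherical outside $S$, with $\int_X|\phi|^2=1$. Then
\begin{equation}\label{fourier}
\phi=c_\phi\Sigma_W,\qquad W\text{ normalized},\qquad |c_\phi|=q^{o(1)}.
\end{equation}
Indeed, by Rankin--Selberg unfolding, $|c_\phi|^{-2}$ is an absolute constant times $\operatorname{Res}_{s=1}L^S(s,\pi\times\tilde\pi)/\zeta^S(2)$, and \eqref{adjoint} applies.

If $W_\infty$ is a unit vector of $\SO(2)$-weight $O(1)$, the standard estimates for Whittaker functions give
\begin{equation}\label{archW}
W_\infty(a(y))\ll(1+|y|)^{-10}.
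\end{equation}

\subsection{Local representations}\label{local}

Let $I_p\subset K_p$ be the group of matrices that are upper triangular modulo $p$. Let $I_p^+\subset I_p$ be the subgroup with diagonal entries congruent to $1$, and let $K_p^+=1+pM_2(\BZ_p)$. For $\alpha,\beta\in\BF_p$ define a character of $I_p^+$ by
\[
\chi_{\alpha,\beta}\begin{pmatrix}a&b\\pc&d\end{pmatrix}=e\left(\frac{\alpha b+\beta c}{p}\right).
\]
An \emph{$(\alpha,\beta)$-vector} is a vector on which $I_p^+$ acts by $\chi_{\alpha,\beta}$. Any such vector is fixed by $1+p^2M_2(\BZ_p)$. Put
\[
\eta_p=\begin{pmatrix}0&1\\p&0\end{pmatrix},\qquad K_p'=\eta_pK_p\eta_p^{-1}.
\]
Both $K_p$ and $K_p'$ contain $I_p$. The element $\eta_p$ normalizes $I_p^+$ and interchanges $b$ and $c$. So it sends $(\alpha,\beta)$-vectors to $(\beta,\alpha)$-vectors.

Let $\pi$ come from a newform of type $(d,q)$.

Suppose first that $p\mid d$. Then $\pi_p$ has conductor $p^3$, and its central character is trivial on $1+p\BZ_p$. No principal series or special representation has both properties. So $\pi_p$ is supercuspidal, and it is a simple supercuspidal representation \cite{KL15}. This means that there are $\alpha,\beta\in\BF_p^\times$ and $u\in\BZ_p^\times$ such that $\pi_p$ is compactly induced from a unitary character $\tilde\chi$ of the group
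\[
J=ZI_p^+\ \sqcup\ \eta_pa(u)ZI_p^+
\]
which extends $\chi_{\alpha,\beta}$. In particular, $\pi_p$ contains a unit $(\alpha,\beta)$-vector $v$ with
\begin{equation}\label{coefficient}
\langle\pi_p(g)v,v\rangle=\tilde\chi(g)\mathbf 1_J(g).
\end{equation}

Suppose next that $p\mid q/d$. Then $\pi_p$ has conductor dividing $p^2$ and tame central character. By the classification of representations of $G(\BQ_p)$ it has depth zero, that is, $\pi_p^{K_p^+}\neq0$.

\begin{lem}\label{vector}
Let $\sigma$ be an irreducible, infinite-dimensional, unitary representation of $G(\BQ_p)$ of depth zero, and let $\alpha\in\BF_p^\times$. Then $\sigma$ contains a unit $(\alpha,0)$-vector which generates an irreducible representation of $K_p/K_p^+=G(\BF_p)$.
\end{lem}

\begin{proof}
Suppose that $N(\BF_p)$ acts trivially on $\sigma^{K_p^+}$. Then so does $\SL_2(\BF_p)$, and $\sigma^{K_p^+}=\sigma^{I_p^+}$ is stable under $\eta_p$. This space is therefore fixed by $\SL_2(\BZ_p)$ and by its $\eta_p$-conjugate. These groups generate $\SL_2(\BQ_p)$, so $\sigma$ is one-dimensional, a contradiction.

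Hence some irreducible subrepresentation of $\sigma^{K_p^+}$ contains a nontrivial character of $N(\BF_p)$. Conjugating by diagonal matrices, we see that it contains all of them.
\end{proof}

In Theorems \ref{general} and \ref{rs}, exactly one form is simple supercuspidal at each $p\mid q$. Its Langlands parameter is irreducible with Swan conductor $1$, and the other parameters are tame. So the tensor product has no vector fixed by wild inertia. The Euler factor at $p$ is therefore $1$, and the conductor exponent is $8+4=12$ for the triple product and $4+2=6$ for the Rankin--Selberg product.

\subsection{The triple product formula}

Let $\pi_1,\pi_2,\pi_3$ be unitary cuspidal representations, unramified outside $S$, whose central characters have product $1$. For unit vectors $v_i\in\pi_{i,v}$ put
\[
\mathcal I_v(v_1,v_2,v_3)=\int_{\PGL_2(\BQ_v)}\prod_{i=1}^3\langle\pi_{i,v}(g)v_i,v_i\rangle\,dg .
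\]

\begin{thm}[Ichino \cite{Ich08}]\label{ichino}
Let $\phi_i=\otimes_vv_{i,v}\in\pi_i$ be spherical outside $S$, with $\int_X|\phi_i|^2=1$ and $\|v_{i,v}\|=1$. There is an absolute constant $c>0$ such that
\[
\left|\int_X\phi_1\phi_2\phi_3\right|^2=c\,\frac{\zeta^S(2)^2L^S(\frac12,\pi_1\times\pi_2\times\pi_3)}{\prod_iL^S(1,\pi_i,\Ad)}\prod_{v\in S}\mathcal I_v(v_{1,v},v_{2,v},v_{3,v}).
\]
\end{thm}

We need two related results. By Harris and Kudla \cite{HK04}, if the central value is nonzero, then the trilinear period is nonzero on the Jacquet--Langlands transfers of the $\pi_i$ to some quaternion algebra over $\BQ$. By Prasad \cite{Pra90}, at each prime $p$ only one of the two quaternion algebras over $\BQ_p$ carries a nonzero invariant trilinear form on the corresponding local representations.

\subsection{The Rankin--Selberg integral}

We recall some standard facts, for which see \cite{GJ79} and \cite{MV10}. Let $\pi_2,\pi_3$ be cuspidal and unramified outside $S$, and let $\omega$ be the product of their central characters. For real $t\ne0$, let $\pi_1$ be the unitary principal series $|\cdot|^{it}\boxplus\omega^{-1}|\cdot|^{-it}$. Take a section $\Phi=\otimes_v\Phi_v\in\pi_1$. We require that each $\Phi_v$ has $L^2$ norm one on the standard maximal compact subgroup, and that $\Phi_p=1$ on $K_p$ for $p\notin S$.

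Let $E$ be $L^S(1+2it,\omega)$ times the Eisenstein series attached to $\Phi$. Its Fourier expansion is
\begin{equation}\label{eis}
E=L^S(1+2it,\omega)\,(\Phi+M\Phi)+c_E\Sigma_{W_1},\qquad |c_E|=q^{o(1)}.
\end{equation}
Here $M$ is the standard intertwining operator, which is unitary. The function $W_1$ is normalized, and $W_{1,v}$ is proportional to the Jacquet integral of $\Phi_v$. The estimate for $c_E$ holds because, by Plancherel's formula, the Jacquet integral of $\Phi_v$ has norm bounded above and below by absolute constants.

For $\phi_i=c_{\phi_i}\Sigma_{W_i}$ as in \eqref{fourier}, unfolding gives
\begin{equation}\label{unfold}
\int_XE\phi_2\phi_3=c'\,c_{\phi_2}c_{\phi_3}\,L^S(\tfrac12+it,\pi_2\times\pi_3)\prod_{v\in S}\Psi_v .
\end{equation}
Here $c'>0$ is absolute and, with $K_\infty=\SO(2)$,
\[
\Psi_v=\int_{K_v}\int_{\BQ_v^\times}\Phi_v(a(y)k)\,W_{2,v}(a(y)k)\,W_{3,v}(a(-y)k)\,\frac{d^\times y}{|y|}\,dk .
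\]
This integral converges absolutely and is a $G(\BQ_v)$-invariant trilinear form. It is not identically zero: choose $W_{2,v}$ and $W_{3,v}$ in the Kirillov model so that the inner integral is nonzero at $k=1$, and let $\Phi_v$ concentrate near $B$.

\subsection{The archimedean place}

\begin{lem}\label{arch}
Let the forms have size at most $R$.
\begin{enumerate}
\item[(a)] For $|t|\le R$ there are unit vectors of weights $O(1)$ with $|\Psi_\infty|\gg1$.
\item[(b)] Suppose that $L(\frac12,\pi_1\times\pi_2\times\pi_3)\ne0$, and that $\mathcal I_p$ is not identically zero for any $p\mid q$. Then there are unit vectors of weights $O(1)$ with $|\mathcal I_\infty|\gg1$.
\end{enumerate}
\end{lem}

\begin{proof}
The archimedean parameters lie in a compact set. For fixed weights, both integrals depend continuously on the parameters. So it suffices to find, at each point of this set, weight vectors for which the integral is nonzero. For (a) this follows from the nonvanishing of $\Psi_\infty$, since weight vectors span a dense subspace.

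For (b), suppose first that one of the $\pi_{i,\infty}$ is a principal series. If all three are tempered, then $\mathcal I_\infty$ is a nonzero constant times $|\Psi_\infty|^2$ \cite[Lemma 3.4.2]{MV10}. In polarized form, this identity writes the integral of three matrix coefficients as the product of $\Psi_\infty$ and the corresponding form on the contragredients. Both sides are holomorphic in the parameters while the exponents are less than $1/6$. So the identity extends to our range, as in \cite{NPS14}. Hence $\mathcal I_\infty$ comes from a nonzero Hermitian form of rank one, and it is nonzero on some triple of weight vectors.

If all three are discrete series, there are only $O(1)$ possibilities for them, and it is enough to treat the given triple. By Prasad's theorem, the quaternion algebra supplied by Harris and Kudla is split at every finite place. So it is split. The period on $X$ is then nonzero on some pure tensors whose archimedean components are weight vectors. Ichino's formula, with $S$ enlarged if necessary, shows that $\mathcal I_\infty\ne0$ on these vectors.
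\end{proof}

\section{Proof of Theorem \ref{general}}

\subsection{Setup and reduction to a period}\label{setup}

Let $\pi_i$ be generated by $f_i$. We may assume that the central value is nonzero.

Let $p\mid q$. Let $l$ be the index with $p\mid q_l$, and let $i<j$ be the other two indices. We choose unit vectors as follows.
\begin{itemize}
\item $v_{l,p}$ is the $(\alpha,\beta)$-vector of \eqref{coefficient}.
\item $v_{i,p}$ is a $(-\alpha,0)$-vector as in Lemma \ref{vector}. We put $K_{i,p}=K_p$.
\item $v_{j,p}$ is the translate by $\eta_p$ of a $(-\beta,0)$-vector as in Lemma \ref{vector}. It is a $(0,-\beta)$-vector. We put $K_{j,p}=K_p'$.
\end{itemize}

\begin{lem}\label{localint}
We have $\mathcal I_p(v_{1,p},v_{2,p},v_{3,p})=(p^2-1)^{-1}$.
\end{lem}

\begin{proof}
By \eqref{coefficient}, the integrand is supported on $J$. It equals $1$ on $ZI_p^+$, because the three characters have product $1$. An element of the other coset sends $v_{i,p}$ to a $(0,\ast)$-vector. This is orthogonal to $v_{i,p}$ since $\alpha\ne0$, so that coset contributes nothing. The integral is therefore the volume of the image of $I_p^+$ in $\PGL_2(\BZ_p)$, which has index $(p+1)(p-1)$.
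\end{proof}

At infinity we take the vectors of Lemma \ref{arch}(b), and outside $S$ we take spherical vectors. Let $\phi_i\in\pi_i$ be the resulting forms, with $\int_X|\phi_i|^2=1$. Theorem \ref{ichino}, Lemma \ref{localint} and \eqref{adjoint} give
\begin{equation}\label{reduction}
L(\tfrac12,f_1\times f_2\times f_3)\ll q^{2+\eps}\left(\int_X|\phi_1\phi_2\phi_3|\right)^2.
\end{equation}
To estimate the integral we use the compact groups
\[
U_i=\prod_{p\mid q/q_i}K_{i,p},\qquad I(q_1)=\prod_{p\mid q_1}I_p .
\]

\subsection{A local fourth moment inequality}

\begin{lem}\label{finite}
Let $\rho$ be an irreducible unitary representation of $G(\BF_p)$. Let $v\in\rho$ be a unit vector on which $N(\BF_p)$ acts by a nontrivial character. Then for every $w\in\rho$,
\[
\BE_g|\langle\rho(g)v,w\rangle|^4\le18\left(\BE_g|\langle\rho(g)v,w\rangle|^2\right)^2,
\]
where $\BE_g$ is the average over $G(\BF_p)$.
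\end{lem}

\begin{proof}
We may assume that $\|w\|=1$. Let $D=\dim\rho$, so that $p-1\le D\le p+1$. By Schur orthogonality the right side is $18/D^2$.

Let $P_\gamma$, for $\gamma\in\BF_p$, be the projections onto the eigenspaces of $N(\BF_p)$. The unit vectors $\rho(a(y))v$, for $y\in\BF_p^\times$, lie in distinct eigenspaces. By this and Parseval's identity on $\BF_p$,
\[
\sum_{y\in\BF_p^\times}|\langle\rho(a(y))v,w\rangle|^4\le\sum_{\gamma\in\BF_p}\|P_\gamma w\|^4=\frac1p\sum_{x\in\BF_p}|\langle\rho(n(x))w,w\rangle|^2 .
\]
Replace $w$ by $\rho(g)^{-1}w$ and average over $g$. The elements $n(x)$ with $x\ne0$ lie in one conjugacy class $\mathcal U$. Hence
\begin{equation}\label{classsum}
(p-1)\,\BE_g|\langle\rho(g)v,w\rangle|^4\le\frac{1+(p-1)A}{p},
\end{equation}
where $A$ is the average of $|\langle\rho(u)w,w\rangle|^2$ over $u\in\mathcal U$.

Decompose the unit vector $w\otimes\bar w\in\rho\otimes\bar\rho$ into its isotypic components $w_\tau$. The average over a conjugacy class acts by a scalar on each of them, so
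\[
A=\sum_\tau\frac{\operatorname{tr}\tau(n(1))}{\dim\tau}\,\|w_\tau\|^2 .
\]
By the character table of $G(\BF_p)$ \cite[\S5.2]{FH91}, the ratio is $1$ if $\tau=\mu\circ\det$. For every other $\tau$ it is $0$, $1/(p+1)$ or $-1/(p-1)$.

The center acts trivially on $\rho\otimes\bar\rho$. So $\mu\circ\det$ can occur only if $\mu^2=1$, which leaves at most two characters $\mu$. For each of them,
\[
\|w_{\mu\circ\det}\|^2=\BE_g\,\mu(\det g)|\langle\rho(g)w,w\rangle|^2\le\frac1D .
\]
Thus $A\le2/D+1/(p+1)\le3/(p-1)$. By \eqref{classsum}, the fourth moment is at most
\[
\frac{4}{p(p-1)}\le\frac{18}{(p+1)^2}\le\frac{18}{D^2}.\qedhere
\]
\end{proof}

The inequality passes to products of groups by the usual argument with Minkowski's inequality, as in \cite{Bon70}. Let $H(x,y)$ be a function on a product of two probability spaces. Suppose that $\|H\|_{L^4_x}\le C_1\|H\|_{L^2_x}$ for every $y$, and that $\|H\|_{L^4_y}\le C_2\|H\|_{L^2_y}$ for every $x$. Then
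\[
\|H\|_{4}\le C_2\big\|\|H\|_{L^2_y}\big\|_{L^4_x}\le C_2\big\|\|H\|_{L^4_x}\big\|_{L^2_y}\le C_1C_2\|H\|_2 .
\]

Fix $g\in G(\BA)$ and consider the function $u\mapsto\phi_i(gu)$ on $U_i$. If all components of $u$ except $u_p$ are fixed, it has the form $\ell(\pi_{i,p}(u_p)v_{i,p})$ for a linear functional $\ell$. Lemma \ref{finite} applies to this function, after conjugation by $\eta_p$ when $K_{i,p}=K_p'$. By induction on the number of primes,
\begin{equation}\label{hyper}
\BE_{U_i}|\phi_i|^4\le18^{\nu(q)}\left(\BE_{U_i}|\phi_i|^2\right)^2\quad\text{at every point of }X.
\end{equation}

\subsection{Mean squares over maximal compact subgroups}

We call a normalized Whittaker function $W$ \emph{admissible} if $W_\infty$ has weight $O(1)$ and, for each $p\mid q$, $W_p$ is an $(\alpha,\beta)$-vector for some $\alpha,\beta\in\BF_p$. We use the same word for the corresponding cusp form in \eqref{fourier}. The forms $\phi_i$ are admissible.

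\begin{lem}\label{sup}
\begin{enumerate}
\item[(a)] Let $W$ be admissible, and attached either to one of our cuspidal representations or to the principal series in \eqref{eis} with $|t|\le R$. If $g=n(x)a(y)\in G(\BR)$ and $y\ge1/2$, then
\[
\int_{K_f}|\Sigma_W(gk)|^2\,dk\ll q^\eps .
\]
\item[(b)] Let $\phi$ be an admissible cusp form, and let $V=\prod_{p\mid q}V_p$ with each $V_p\in\{K_p,K_p'\}$. Then $\BE_V|\phi|^2\ll q^\eps$ uniformly on $X$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Replace $k$ by $n(b)k$ and integrate over $b\in\widehat\BZ$. The term $\xi$ of $\Sigma_W$ is multiplied by $\psi(\xi b)$, so terms in different classes modulo $\BZ$ are orthogonal. Within each class apply Cauchy--Schwarz with the summable weights $(1+|\xi|)^{-2}$. This bounds the integral by a constant times
\[
\sum_{\xi\in\BQ^\times}(1+|\xi|)^2|W_\infty(a(\xi y))|^2\prod_pm_p(\operatorname{ord}_p\xi),
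\]
where $m_p(j)=\int_{K_p}|W_p(a(p^j)k)|^2\,dk$. By \eqref{archW} and $y\ge1/2$, the archimedean factor is $O(|\xi|^{-\eps})$. The sum is therefore
\[
\ll\prod_p\sum_{j\in\BZ}p^{-j\eps}m_p(j).
\]

The primes $p\nmid q$ contribute $\sum_{(n,q)=1}|\lambda(n)|^2n^{-1-\eps}$. This is $O(q^\eps)$, by \eqref{adjoint} in the cuspidal case and by the divisor bound otherwise.

Let $p\mid q$. Every $K_p$-translate of $W_p$ is a unit vector fixed by $N(p^2\BZ_p)$. So $\sum_jm_p(j)=1$, and $m_p(j)=0$ for $j<-2$. The factor at $p$ is thus at most $p^{2\eps}$.

(b) Translation by $\eta_p$ preserves admissibility, so we may assume that $V_p=K_p$ for all $p$. Then $\BE_V|\phi|^2$ is invariant under $\SO(2)K_f$, so it is a function on $\SL_2(\BZ)\bs\mathbb H$. Now apply (a) on the standard fundamental domain, together with \eqref{fourier}.
\end{proof}

\subsection{A weighted H\"older inequality}

We state the next result for a general first factor, so that it can be used again in Section \ref{rsproof}.

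\begin{prop}\label{holder}
Let $F_1\ge0$ be a measurable function on $X$, invariant under an open subgroup of $K_f$, such that $\BE_{U_1}(F_1^2)\le18^{\nu(q)}(\BE_{U_1}F_1)^2$. Put $b=\BE_{I(q_1)}\BE_{U_1}F_1$. Then
\[
\left(\int_XF_1^{1/2}|\phi_2\phi_3|\right)^4\ll q^\eps\int_Xb^2 .
\]
\end{prop}

\begin{proof}
Put $F_i=|\phi_i|^2$ for $i=2,3$, and $B_i=\BE_{U_i}F_i$ for $i=1,2,3$. These averages are finite sums. So $F_i$ vanishes wherever $B_i$ does, and $B_1$ vanishes wherever $b$ does. With the convention $0/0=0$,
\[
(F_1F_2F_3)^2=\frac{bF_1^2}{B_1}\cdot\frac{F_2^2}{B_2}\cdot\frac{F_3^2}{B_3}\cdot\frac{B_1B_2B_3}{b}.
\]
Take fourth roots and apply H\"older's inequality. This gives
\begin{equation}\label{four}
\left(\int_X(F_1F_2F_3)^{1/2}\right)^4\le\int_X\frac{bF_1^2}{B_1}\ \int_X\frac{F_2^2}{B_2}\ \int_X\frac{F_3^2}{B_3}\ \int_X\frac{B_1B_2B_3}{b}.
\end{equation}
We estimate each factor by averaging its integrand over a compact group, which does not change the integral.

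The groups $U_1$ and $I(q_1)$ involve different primes, so $b/B_1$ is $U_1$-invariant. Averaging over $U_1$ and then over $I(q_1)$, we get
\[
\int_X\frac{bF_1^2}{B_1}\le18^{\nu(q)}\int_XbB_1=18^{\nu(q)}\int_Xb^2 .
\]

For $i=2,3$, averaging over $U_i$ and using \eqref{hyper}, we get
\[
\int_X\frac{F_i^2}{B_i}\le18^{\nu(q)}\int_XB_i=18^{\nu(q)}.
\]

For the last factor, note that $I(q_1)\subset U_2\cap U_3$. So $B_2$, $B_3$ and $b$ are all $I(q_1)$-invariant, and averaging over $I(q_1)$ replaces $B_1$ by $b$. Next, $B_3$ is invariant under $V=\prod_{p\mid q_2}K_{3,p}\subset U_3$. Hence
\[
\int_X\frac{B_1B_2B_3}{b}\le\int_XB_2B_3=\int_X\left(\BE_{VU_2}|\phi_2|^2\right)B_3\ll q^\eps .
\]
The last step uses Lemma \ref{sup}(b), which applies because $VU_2$ has a factor $K_p$ or $K_p'$ at every $p\mid q$. Inserting these estimates in \eqref{four} proves the proposition.
\end{proof}

\subsection{Hecke operators and the end of the proof}

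By \eqref{hyper}, we may take $F_1=|\phi_1|^2$ in Proposition \ref{holder}. It remains to bound the corresponding function $b$.

\begin{lem}\label{gap}
For $b=\BE_{I(q_1)}\BE_{U_1}|\phi_1|^2$ we have
\[
\int_Xb^2\ll q^\eps\left(1+q_1r^{-1+2\theta}\right).
\]
\end{lem}

\begin{proof}
Recall that $K_{1,p}=K_p$ for every $p\mid q/q_1$. Let $p\mid r$. Then $\pi_{1,p}$ is unramified, and its space of $K_p^+$-fixed vectors is the sum of the trivial and the Steinberg representation of $G(\BF_p)$. The vector $v_{1,p}$ lies in the Steinberg summand.

Let $v^\circ$ be a spherical unit vector. Its translate $\eta_pv^\circ$ is fixed by $I_p\supset K_p^+$. So we can write $\eta_pv^\circ=\kappa v^\circ+v'$ with $v'$ in the Steinberg summand. We have
\[
|\kappa|=\frac{|\lambda(p)|\sqrt p}{p+1}\le\frac{p^\theta+p^{-\theta}}{p^{1/2}+p^{-1/2}}<0.946,
\]
so $\|v'\|^2\ge1/10$. By Schur orthogonality, for every linear functional $\ell$,
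\[
\int_{K_p}|\ell(k\eta_pv^\circ)|^2\,dk\ge\int_{K_p}|\ell(kv')|^2\,dk=\|v'\|^2\int_{K_p}|\ell(kv_{1,p})|^2\,dk .
\]

Let $\phi^\circ$ be the form obtained from $\phi_1$ by replacing $v_{1,p}$ with $v^\circ$ at every $p\mid r$. It is admissible. Applying the last inequality at these primes one at a time, we obtain
\[
b\le10^{\nu(q)}\,\mathcal T_rh,\qquad h=\BE_{I(q_1)}\BE_{U_1}|\phi^\circ|^2,
\]
where $\mathcal T_r=\prod_{p\mid r}\mathcal T_p$ and $\mathcal T_ph(g)=\int_{K_p}h(gk\eta_p)\,dk$.

The function $h$ is invariant under $\SO(2)$, under $I(q_1)$, and under $K_p$ for $p\nmid q_1$. So it is a function on $\Gamma_0(q_1)\bs\mathbb H$. It is nonnegative and has mean $1$. By positivity and Lemma \ref{sup}(b),
\[
h\le\prod_{p\mid q_1}(p+1)\cdot\BE_{K_f}|\phi^\circ|^2\ll q_1q^\eps .
\]
Hence $\int_Xh^2\ll q_1q^\eps$.

The operator $\mathcal T_p$ is the Hecke operator at $p$, scaled so that it fixes the constants. On their orthogonal complement in $L^2(\Gamma_0(q_1)\bs\mathbb H)$, the spectral decomposition shows that it has norm at most $2p^{\theta-1/2}$. Therefore
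\[
\int_X(\mathcal T_rh)^2\le1+4^{\nu(q)}r^{2\theta-1}\int_Xh^2,
\]
and the lemma follows.
\end{proof}

Proposition \ref{holder} and Lemma \ref{gap} give
\[
\left(\int_X|\phi_1\phi_2\phi_3|\right)^2\ll q^\eps\left(1+q_1r^{-1+2\theta}\right)^{1/2}.
\]
Together with \eqref{reduction}, this proves Theorem \ref{general}, and hence Theorem \ref{main}. \qed

\section{Proof of Theorem \ref{rs}}\label{rsproof}

\subsection{Setup and the local integrals}

We may assume that $q$ is large, since otherwise the convexity bound suffices. Suppose first that $t\ne0$. Put $q_1=1$ and let $\pi_1=|\cdot|^{it}\boxplus\omega^{-1}|\cdot|^{-it}$. Its local components are irreducible and unitary, and they have depth zero at the primes dividing $q$. So we can choose the vectors at these primes exactly as in Section \ref{setup}. In particular $\Phi_p$ is a $(-\alpha,0)$-vector, and $U_1=\prod_{p\mid q}K_p$. At infinity we use Lemma \ref{arch}(a).

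\begin{lem}\label{localrs}
For $p\mid q$ we have $|\Psi_p|^2=1/(p(p+1))$.
\end{lem}

\begin{proof}
Translate all three vectors by $\eta_p$. This changes neither $\Psi_p$ nor their norms. Now $\Phi_p$ is a $(0,-\alpha)$-vector, and the two Whittaker functions are a $(\beta,\alpha)$-vector and a $(-\beta,0)$-vector.

Let $w$ be the Weyl element. Then
\[
K_p=B(\BZ_p)I_p^+\ \sqcup\ B(\BZ_p)wI_p^+,
\]
and the first part is $I_p$. The element $w$ conjugates the lower unipotent subgroup of $I_p^+$ into $N$. Since $\Phi_p$ is left $N$-invariant and $\alpha\ne0$, it follows that $\Phi_p(w)=0$. Thus $\Phi_p|_{K_p}$ is supported on $I_p$, where it has constant modulus $\sqrt{p+1}$.

The inner integral in $\Psi_p$ is, as a function of $k$, left $B(\BZ_p)$-invariant and right $I_p^+$-invariant. Hence
\[
|\Psi_p|=\frac1{\sqrt{p+1}}\left|\int_{\BQ_p^\times}W_{2,p}(a(y))W_{3,p}(a(-y))|y|^{it-1/2}\,d^\times y\right|.
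\]
The group $N(\BZ_p)$ acts on $W_{2,p}$ and $W_{3,p}$ by inverse characters of order $p$, and $a(1+p\BZ_p)$ fixes both. So $W_{2,p}(a(y))$ and $W_{3,p}(a(-y))$ are multiples of the characteristic function of the same coset $y_0(1+p\BZ_p)$, where $|y_0|=p$. Both have norm one. The last integral therefore has modulus $p^{-1/2}$.
\end{proof}

By \eqref{fourier}, \eqref{unfold} and Lemma \ref{localrs},
\begin{equation}\label{rsred}
L(\tfrac12+it,f_2\times f_3)\ll q^{1+\eps}\int_X|E\phi_2\phi_3| .
\end{equation}

\subsection{Estimation of the period}

Up to the center and a null set, $X$ is parametrized by the elements $g=n(x)a(y)k$, where $x+iy$ lies in the standard fundamental domain for $\SL_2(\BZ)$ and $k\in\SO(2)K_f$. We use these coordinates to regard $y$ and
\[
F_1(g)=|c_E\Sigma_{W_1}(g)|^2
\]
as functions on $X$.

We first treat the nonconstant part of \eqref{eis}. The value $\Sigma_{W_1}(g)$ is linear in each local component of $W_1$. So the proof of \eqref{hyper} shows that $F_1$ satisfies the hypothesis of Proposition \ref{holder}. By Lemma \ref{sup}(a), $b=\BE_{U_1}F_1\ll q^\eps$. Hence
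\begin{equation}\label{nonconst}
\int_XF_1^{1/2}|\phi_2\phi_3|\ll q^\eps .
\end{equation}

Next we treat the constant term. Both $\Phi$ and $M\Phi$ are unit vectors, of a single weight at infinity and spherical outside $S$. At $p\mid q$ they are $(-\alpha,0)$-vectors. A $(-\alpha,0)$-vector in a principal series vanishes on $I_p$, because it is left $N$-invariant. It has constant modulus on $B(\BZ_p)wI_p^+$, which has volume $p/(p+1)$. So in our coordinates
\[
|\Phi(g)|+|M\Phi(g)|\le2y^{1/2}\prod_{p\mid q}(1+p^{-1})^{1/2}\ll q^\eps y^{1/2}.
\]
The function $y^{1/2}$ is $K_f$-invariant and integrable on $X$. By Lemma \ref{sup}(b),
\begin{equation}\label{const}
\int_Xy^{1/2}|\phi_2\phi_3|\le\int_Xy^{1/2}\,\BE_{K_f}\left(|\phi_2|^2+|\phi_3|^2\right)\ll q^\eps .
\end{equation}

Finally, $L^S(1+2it,\omega)\ll q^\eps/|t|$ for $0<|t|\le R$. Combining this with \eqref{eis} and \eqref{rsred}--\eqref{const}, we obtain
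\begin{equation}\label{almost}
t\,L(\tfrac12+it,f_2\times f_3)\ll q^{1+\eps}\qquad(|t|\le R).
\end{equation}
This proves the theorem for $|t|\ge1/\log q$.

\subsection{The central point}

The function $H(s)=(s-\frac12)L(s,f_2\times f_3)$ is holomorphic on the disc $|s-\frac12|\le\frac14$. It is $O(q^{10})$ there by the convexity bound, and it is $O(q^{1+\eps})$ on the vertical diameter by \eqref{almost}.

Apply the two-constants theorem to each half-disc. Seen from a point within $1/\log q$ of $\frac12$, the semicircle has harmonic measure $O(1/\log q)$. So $H(s)\ll q^{1+\eps}$ on the circle $|s-\frac12|=1/\log q$. By the maximum principle, $L(s,f_2\times f_3)\ll q^{1+\eps}\log q$ inside this circle. This completes the proof of Theorem \ref{rs}. \qed

\end{document}
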